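\documentclass[12pt,a4paper]{article}
\usepackage[hmarginratio=1:1,bmargin=1.3in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{\textbf{\scshape Conductor and height of wildly ramified abelian varieties}}
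\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{\textsc{Introduction}}

\subsection{Context and motivation}

By Ogg's formula (\cite{Ogg}, completed in \cite{Sai}), the conductor exponent of an elliptic curve over a local field is at most the valuation of its minimal discriminant. Over the function field of a curve, the degree of the conductor is therefore at most twelve times the height. This holds in every characteristic. It allows one to control by the height everything that is controlled by the conductor: the ramification of the torsion fields, the degree of the $L$-function, the Mordell--Weil rank.

In higher dimension, the local invariant which enters into the height is the base change conductor $c(A)$ of Chai \cite{Cha}. For tori, it is half the Artin conductor of the character group (Chai, Yu and de Shalit \cite{CY}). There is also a formula for abelian varieties with potential complex multiplication (Chai and Kappen \cite{CK}), and Jacobians can be studied through regular models of curves (\cite{Sai}, \cite{HN}). In general, $c(A)$ is not an isogeny invariant \cite{Cha}, so the Tate module does not determine it. The natural problem is then to decide whether Ogg's \emph{inequality} survives: does $c(A)$ bound the additive part of the conductor?

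The difficulty lies in the Swan conductor. It vanishes if $A$ is semistable, or if the residue characteristic $p$ is larger than $2g+1$, where $g=\dim A$. Over a $p$-adic field, it is bounded in terms of $g$ and of the absolute ramification index (\cite{LRS}, \cite{BK}). In equal characteristic $p\leq 2g+1$, it can be arbitrarily large, even when wild inertia acts trivially on the Lie algebra of the semistable reduction. Global statements are accordingly often made under a hypothesis which excludes wild ramification. This is the case for the classical finiteness theorems of Zarhin and Moret-Bailly, which concern the stable height (see \cite{MB}), and for part of the work of Hindry and Pacheco \cite{HP} on the analogue of the Brauer--Siegel theorem.

The aim of this article is to prove an inequality of Ogg's type for all abelian varieties, in all characteristics, and to draw its global consequences.

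\begin{remark}
Comparisons between conductor, height and component groups are a central tool in \cite{HP}. Our global arguments follow the strategy of that paper and of \cite{MB}, and we claim no novelty for the global statements in the semistable or tame case. The new point is the bound on the Swan conductor. For $g\geq 2$, we know of no earlier such bound valid for all abelian varieties in characteristic $p$.
\end{remark}

\subsection{Organization of the article}

Section 1 gathers preliminary results on automorphisms of semi-abelian varieties, on conductors and on moduli spaces.

Section 2 contains the local study. Its main result is the following.

\begin{theorem} (Theorems \ref{upper} and \ref{lower}) \label{A}
Let $A$ be an abelian variety of dimension $g$ over a complete discretely valued field with perfect residue field. Let $f(A)$ be its conductor exponent and $\tau(A)$ its toric rank. Let $G$ be its finite monodromy group and $P\subseteq G$ the wild inertia subgroup. Then:
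$$\frac{2}{g}\,c(A)\;\leq\; f(A)-\tau(A)\;\leq\; 16\,(|G|-1)\,c(A),\qquad \Sw(A)\leq 16\,(|P|-1)\,c(A).$$
\end{theorem}

The order of $G$ is bounded in terms of $g$. Thus $c(A)$ and $f(A)-\tau(A)$ agree up to a factor which depends only on the dimension. The proof of the upper bounds consists in estimating in two ways the determinant of the base change morphism on jets of large order.

Section 3 contains the global study.

\begin{theorem} (Theorem \ref{global}) \label{B}
For each $g\geq 1$ there is a constant $C(g)$ with the following property. If $A$ is an abelian variety of dimension $g$ over the function field of a curve over a perfect field, then the degree $\mathfrak f(A)$ of its conductor and its height $h(A)$ satisfy:
$$\mathfrak f(A)\leq C(g)\,h(A).$$
\end{theorem}

The constant depends neither on the curve nor on the characteristic, and no polarization is involved.

Section 4 gives the applications over a finite ground field.

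\begin{theorem} (Theorems \ref{northcott}, \ref{rank} and \ref{BS}) \label{C}
Let $K$ be the function field of a curve over $\mathbb F_q$, of any characteristic. Let $g\geq 1$ and $\varepsilon>0$, and let $A$ range over all abelian varieties of dimension $g$ over $K$. Put $H(A)=q^{h(A)}$.
\begin{itemize}
\item[(i)] Up to $K$-isomorphism, only finitely many $A$ have height less than a given bound.
\item[(ii)] One has $\rk A(K)\ll (h(A)+2)/\log (h(A)+2)$.
\item[(iii)] One has $\Reg(A)\gg H(A)^{-\varepsilon}$. If $\Sha(A)$ is finite, then:
$$H(A)^{-\varepsilon}\ll |\Sha(A)|\cdot\Reg(A)\ll H(A)^{1+\varepsilon}.$$
\end{itemize}
The implied constants depend only on $K$, $g$ and $\varepsilon$.
\end{theorem}

\begin{remark}
The constants are not shown to be optimal. When $|G|=2$, Theorem \ref{A} gives the constant $16$ in every dimension, and Example \ref{example} shows that no constant smaller than $12$ is possible.
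\end{remark}

\subsection{Notation}

\noindent\textbf{Abelian varieties.} Throughout, $A$ is an abelian variety of dimension $g\geq 1$ and $A^t$ is its dual. The letter $\ell$ denotes a prime different from the residue characteristics, and $V_\ell$ is the rational Tate module.

\medskip
\noindent\textbf{Local invariants.} Let $F$ be a complete discretely valued field with perfect residue field, let $A$ be defined over $F$, and let $\mathcal N$ be its N\'eron model. We write $\tau(A)$ and $u(A)$ for the toric and unipotent ranks of the special fibre of $\mathcal N$, and $\Sw(A)$ for the Swan conductor of $V_\ell A$. The conductor exponent is
$$f(A)=\tau(A)+2u(A)+\Sw(A).$$
Let $L/F$ be a finite separable extension of ramification index $e$ such that $A_L$ is semistable, and let $\mathcal A$ be the N\'eron model of $A_L$. The identity of $A_L$ extends to the base change morphism $\varphi:\mathcal N\times_{\mathcal O_F}\mathcal O_L\to\mathcal A$. The base change conductor is
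$$c(A)=\frac1e\,\mathrm{length}_{\mathcal O_L}\,\mathrm{Coker}(\Lie\varphi).$$
It does not depend on $L$. None of these invariants changes when $F$ is replaced by the completion $\breve F$ of its maximal unramified extension. There is a smallest extension of $\breve F$ over which $A$ is semistable. It is Galois, and its Galois group is the \emph{finite monodromy group} of $A$.

\medskip
\noindent\textbf{Global invariants.} Let $X$ be a smooth projective geometrically connected curve over a perfect field $k$, and let $A$ be defined over $K=k(X)$. A subscript $v$ refers to the completion at a closed point $v$ of $X$. If $\mathcal N$ is the N\'eron model of $A$ over $X$, we put:
$$h(A)=-\deg\det\Lie\mathcal N,\qquad \mathfrak f(A)=\sum_v f_v(A)\deg v.$$
All degrees, including those on finite covers of $X$, are taken over $k$.

\section{\textsc{Preliminaries}}

\subsection{Automorphisms of semi-abelian varieties}

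The fixed scheme of an automorphism of order divisible by $p$ is usually not reduced. The following lemma bounds its thickness.

\begin{lemma}\label{fixed}
Let $B$ be a semi-abelian variety of dimension $g$ over an algebraically closed field $k$, and let $s$ be an automorphism of finite order of the algebraic group $B$. Suppose that $N=\mathrm{Ker}(s-1)$ has codimension $d\geq 1$. Then there are formal coordinates $x_1,\dots,x_g$ of $B$ at the origin, and integers $q_1,\dots,q_d\geq 1$, such that the ideal of $N$ in $k[[x_1,\dots,x_g]]$ is $(x_1^{q_1},\dots,x_d^{q_d})$ and
$$\sum_{j=1}^d\frac1{q_j}\geq\frac d4.$$
\end{lemma}

\begin{proof}
The completed local ring at the origin of a group scheme of finite type over a perfect field has the form $k[[y_1,\dots,y_m]]/(y_1^{q_1},\dots,y_r^{q_r})$, with $r\geq 0$ and all $q_j>1$ (\cite{SGA3}, VII$_{\mathrm B}$, \S5; in characteristic $0$ one has $r=0$). Apply this to $N$. Lift the $y_j$ to $\widehat{\mathcal O}_{B,0}$, and complete these lifts to a system of coordinates by elements of the ideal of $N$. Give the exponent $1$ to these last elements. After renumbering, the ideal of $N$ has the required form.

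The product $q_1\cdots q_d$ is the generic multiplicity of $N$. Since $N\to N/N_{\mathrm{red}}$ is smooth, it is also the order of $N/N_{\mathrm{red}}$. Let $B'=(s-1)B$, a semi-abelian variety of dimension $d$. If $s^n=1$, then $1+s+\dots+s^{n-1}$ vanishes on $B'$. The kernel of $s-1$ on $B'$ is therefore killed by $n$, so $s-1$ is an isogeny of $B'$. It is the composite of two isogenies
$$B'\longrightarrow B/N_{\mathrm{red}}\longrightarrow B',$$
and the second has degree $q_1\cdots q_d$.

The degree of $s-1$ on $B'$ is the product of its degrees on the toric and abelian parts. It is thus equal to $|\chi(1)|$, where $\chi\in\mathbb Z[T]$ is the characteristic polynomial of $s$ on $V_\ell B'$. This polynomial has at most $2d$ roots, all of them roots of unity. Hence $q_1\cdots q_d\leq 4^d$. The inequality of arithmetic and geometric means now gives $\sum 1/q_j\geq d\,(q_1\cdots q_d)^{-1/d}\geq d/4$.
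\end{proof}

\subsection{The conductor in terms of the semistable reduction}\label{setup}

In this paragraph and in Section 2, the field $F$ is complete and discretely valued, with algebraically closed residue field $k$. We let $L$ be the smallest extension of $F$ over which $A$ is semistable. Put $G=\Gal(L/F)$ and $e=|G|$. Let $\pi$ be a uniformizer of $L$ and $v_L$ the normalized valuation. For $\sigma\neq 1$ in $G$, put $i(\sigma)=v_L(\sigma\pi-\pi)$. The ramification groups are $G=G_0\supseteq P=G_1\supseteq G_2\supseteq\cdots$.

The group $G$ acts semilinearly on $\mathcal A$. It therefore acts by $k$-automorphisms on the semi-abelian variety $B=\mathcal A_k^0$. We write $d(\sigma)$ for the codimension of $B^\sigma$ in $B$.

\begin{lemma}\label{artin}
There is a faithful $\ell$-adic representation $W$ of $G$, of dimension $2g$ and with rational character $\theta$, such that:
\begin{itemize}
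\item[(i)] $\dim W^H=2\dim B^H$ for every subgroup $H$ of $G$;
\item[(ii)] the Artin conductor of $W$ is $f(A)-\tau(A)$, and its Swan conductor is $\Sw(A)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the description of $V=V_\ell A$ in \cite{SGA7}, IX, \S\S2--4. The subspace $V^f$ fixed by $\Gal(F^s/L)$ is $V_\ell B$. By the orthogonality theorem, a polarization identifies $V/V^f$ with the dual of $V_\ell T$, where $T$ is the maximal torus of $B$. Put $W=V^f\oplus V/V^f$. It is a representation of $G$ with rational character, and (i) follows by treating $T$ and $B/T$ separately. If a subgroup $H$ acts trivially on $W$, then $\Gal(F^s/L^H)$ acts unipotently on $V$. So $A$ is semistable over $L^H$, and $H=1$.

The morphism $\mathcal N_k^0\to (B^G)^0_{\mathrm{red}}$ kills the unipotent part. It is an isomorphism on rational Tate modules, both being equal to $V^{\Gal(F^s/F)}$. Hence $\dim B^G=g-u(A)$, and $\codim W^G=2u(A)$. Finally, $V$ and $W$ have the same Swan conductor, since they have the same semisimplification. This proves (ii).
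\end{proof}

The usual formulas for conductors (\cite{Ser}, VI, \S2) now read:
\begin{gather}
f(A)-\tau(A)=\frac1e\sum_{\sigma\in G\setminus\{1\}}i(\sigma)\,(2g-\theta(\sigma))=\frac1e\sum_{j\geq0}|G_j|\codim W^{G_j},\label{eqartin}\\
\Sw(A)=\frac1e\sum_{\sigma\in P\setminus\{1\}}(i(\sigma)-1)\,(2g-\theta(\sigma)).\label{eqswan}
\end{gather}

\subsection{Moduli spaces}\label{moduli}

Let $\gamma\geq 1$ and $n\in\{3,4\}$. Let $M$ be the fine moduli scheme, over $\mathbb Z[1/n,\zeta_n]$, of principally polarized abelian varieties of dimension $\gamma$ with a symplectic level $n$ structure. We shall use the following results of Faltings and Chai \cite{FC}.

\begin{itemize}
\item[(M1)] There is a smooth projective toroidal compactification $\overline M$ of $M$. Its boundary $D$ is a relative divisor with normal crossings, and the universal abelian scheme extends to a semi-abelian scheme $\mathcal G$ over $\overline M$ (IV.6.7 and V.5.8).
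\item[(M2)] There are a projective scheme $M^*$ containing $M$ as an open subscheme, a morphism $\rho:\overline M\to M^*$ extending the identity of $M$ with $\rho^{-1}(M)=M$, and an ample line bundle $\mathcal L$ on $M^*$ such that $\rho^*\mathcal L$ is a positive power of $(\det\Lie\mathcal G)^{-1}$ (V.2.5).
\item[(M3)] There is a finite set $\Sigma$ of positive semi-definite integral symmetric forms on $\mathbb Z^\gamma$ with the following property. Consider a point of $\overline M$ with values in a discrete valuation ring, with generic point in $M$, and meeting $D$ with multiplicity $m\geq 1$. Then the monodromy pairing of the corresponding abelian variety is the non-degenerate quotient of a sum of $m$ elements of $\Sigma$. The order of its geometric component group $\Phi$ is the discriminant of that pairing (III.8.2, IV.5.7 and IV.6.7).
\end{itemize}

In (M3), the elements of $\Sigma$ are the generators of the finitely many smooth cones which define the charts of $\overline M$. The discriminant of the non-degenerate quotient of an integral form of rank $r$ divides all its minors of size $r$, and one of these is non-zero. Hence:
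\begin{equation}\label{eqphi}
|\Phi|\leq C_0\,m^{\gamma},
\end{equation}
where $C_0$ depends only on $\gamma$ and $n$.

\section{\textsc{Abelian varieties over a complete discretely valued field}}

We keep the notation of \S\ref{setup}. This is no restriction for Theorem \ref{A}, since we may replace $F$ by $\breve F$.

\subsection{A count on jets}

\begin{proposition}\label{key}
For every $\sigma\neq 1$ in $G$, one has:
$$i(\sigma)\,d(\sigma)\leq 4e\,c(A).$$
\end{proposition}

\begin{proof}
Write $i=i(\sigma)$ and $d=d(\sigma)$. We have $d\geq1$ by Lemma \ref{artin}. Let $\mathcal O_F[[z_1,\dots,z_g]]$ be the ring of the formal completion of $\mathcal N$ along its unit section, and put $R=\mathcal O_L[[z_1,\dots,z_g]]$. Let $S$ be the ring of the formal completion of $\mathcal A$ along its unit section. The base change morphism induces a $G$-equivariant homomorphism of augmented $\mathcal O_L$-algebras
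$$\varphi^*:S\longrightarrow R,$$
where $G$ acts on $R$ through the coefficients. We proceed in three steps.

\begin{itemize}
\item[(A)] \emph{Equations of the fixed scheme.} Let $I$ be the ideal of $S$ generated by the elements $\sigma y-y$, for $y\in S$. Since $\mathcal O_L=\mathcal O_F[\pi]$, the automorphism $\sigma$ acts trivially on $R/\pi^iR$. Therefore:
\begin{equation}\label{eqI}
\varphi^*(I)\subseteq\pi^iR.
\end{equation}
The image of $I$ in $S/\pi S=\widehat{\mathcal O}_{B,0}$ is the ideal of the fixed scheme $B^\sigma$. Choose coordinates of $S/\pi S$ and integers $q_1,\dots,q_d$ as in Lemma \ref{fixed}. Lift these coordinates to elements $x_1,\dots,x_g$ of the augmentation ideal, so that $S=\mathcal O_L[[x_1,\dots,x_g]]$. There are then elements $y_1,\dots,y_d$ of $I$ with $y_j\equiv x_j^{q_j}\pmod\pi$.

\item[(B)] \emph{The determinant on jets.} Let $m\geq 1$ and let $E_m$ be the set of $a\in\mathbb N^g$ with $a_1+\dots+a_g\leq m$. The sum
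$$s_m=\sum_{a\in E_m}a_j=\frac{m}{g+1}\,|E_m|$$
does not depend on $j$. Consider the map
$$\varphi_m:S/(x_1,\dots,x_g)^{m+1}\longrightarrow R/(z_1,\dots,z_g)^{m+1}$$
between free $\mathcal O_L$-modules of rank $|E_m|$. It respects the filtrations by degree, and its graded pieces are the symmetric powers of the transpose of $\Lie\varphi$. Since $v_L(\det\Lie\varphi)=e\,c(A)$, we get:
\begin{equation}\label{eqdet}
v_L(\det\varphi_m)=e\,c(A)\,s_m.
\end{equation}

\item[(C)] \emph{A lower bound for the determinant.} For $a\in E_m$ and $j\leq d$, write $a_j=q_jb_j+r_j$ with $0\leq r_j<q_j$. Put:
$$w_a=\prod_{j\leq d}y_j^{b_j}x_j^{r_j}\ \prod_{j>d}x_j^{a_j}.$$
We have $w_a\equiv x^a\pmod \pi$. By Nakayama's lemma, the images of the $w_a$ form a basis of the source of $\varphi_m$. By \eqref{eqI}, the element $\varphi_m(w_a)$ is divisible by $\pi^{i(b_1+\dots+b_d)}$. Computing the determinant in this basis gives:
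$$v_L(\det\varphi_m)\geq i\sum_{a\in E_m}\sum_{j\leq d}\Big\lfloor\frac{a_j}{q_j}\Big\rfloor\geq i\Big(s_m\sum_{j\leq d}\frac1{q_j}-d\,|E_m|\Big).$$
\end{itemize}

Compare this with \eqref{eqdet}, divide by $s_m$ and let $m$ tend to infinity. We obtain $e\,c(A)\geq i\sum_{j\leq d}1/q_j$. The right-hand side is at least $id/4$ by Lemma \ref{fixed}.
\end{proof}

\begin{remark}
Bounding the valuation of a determinant from below by the choice of an adapted basis is a familiar device, used for instance in the $p$-adic determinant method of Heath-Brown \cite{HB}. The passage to higher jets is essential here. When $\sigma$ acts trivially on $\Lie B$, all the $q_j$ are larger than $1$, and step (C) gives nothing for $m=1$.
\end{remark}

\subsection{Comparison of the two conductors}

We can now prove the upper bounds in Theorem \ref{A}.

\begin{theorem}\label{upper}
One has $f(A)-\tau(A)\leq16\,(|G|-1)\,c(A)$ and $\Sw(A)\leq16\,(|P|-1)\,c(A)$.
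\end{theorem}

\begin{proof}
Let $\sigma\neq1$. By Lemma \ref{artin}(i), exactly $2d(\sigma)$ eigenvalues of $\sigma$ on $W$ are different from $1$. They are roots of unity, so $0\leq 2g-\theta(\sigma)\leq4d(\sigma)$. Proposition \ref{key} gives:
$$\frac1e\,i(\sigma)\,(2g-\theta(\sigma))\leq16\,c(A).$$
It remains to insert this in \eqref{eqartin} and \eqref{eqswan}.
\end{proof}

The opposite inequality is a standard consequence of the existence of the trace.

\begin{theorem}\label{lower}
One has $2\,c(A)\leq g\,(f(A)-\tau(A))$.
\end{theorem}

\begin{proof}
By the N\'eron mapping property, the trace $\Res_{L/F}A_L\to A$ extends to a morphism $\Res_{\mathcal O_L/\mathcal O_F}\mathcal A\to\mathcal N$. Inside $\Lie A\otimes_FL$, we therefore have $\Tr_{L/F}(\Lie\mathcal A)\subseteq\Lie\mathcal N$.

Let $\mathfrak D$ be the different of $L/F$. Let $(\beta_j)$ be an $\mathcal O_F$-basis of $\mathcal O_L$, and $(\beta_j^*)$ the dual basis of $\mathfrak D^{-1}$. Every $\xi\in\Lie\mathcal A$ is equal to $\sum_j\beta_j^*\Tr_{L/F}(\beta_j\xi)$. So $\mathfrak D$ kills the cokernel of $\Lie\varphi$, and $e\,c(A)\leq g\,v_L(\mathfrak D)$.

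On the other hand, $v_L(\mathfrak D)=\sum_{j\geq0}(|G_j|-1)$. By Lemma \ref{artin}, we have $\codim W^{G_j}\geq2$ whenever $G_j\neq1$. Thus \eqref{eqartin} gives $2v_L(\mathfrak D)\leq e\,(f(A)-\tau(A))$.
\end{proof}

\begin{corollary}
If $A'$ is isogenous to $A$, then $c(A')\leq8g\,(|G|-1)\,c(A)$, whatever the degree of the isogeny.
\end{corollary}

\begin{proof}
The number $f-\tau$ is invariant under isogeny. Apply Theorem \ref{lower} to $A'$ and Theorem \ref{upper} to $A$.
\end{proof}

\begin{example}\label{example}
Let $F=\overline{\mathbb F}_2((t))$ and $j\geq1$. The elliptic curve
$$E_j:\quad y^2+t^{3j}y=x^3+t$$
is the twist of $y^2+y=x^3$ by the quadratic extension $w^2+w=t^{1-6j}$. The group $G$ has order $2$ and acts on $B$ by $\pm1$, hence trivially on $\Lie B$. The equation above is minimal, with discriminant $t^{12j}$. One finds $c(E_j)=j$, $f(E_j)=12j$ and $\tau(E_j)=0$. The powers $E_j^g$ show that, in every dimension, the ratio $(f-\tau)/c$ can be equal to $12$ with $c$ arbitrarily large.
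\end{example}

\noindent\textbf{Question:} Does the inequality $f(A)-\tau(A)\leq12\,c(A)$ hold for all abelian varieties?

\section{\textsc{Abelian varieties over the function field of a curve}}\label{secglobal}

Let $X$ be a smooth projective geometrically connected curve over a perfect field $k$, and let $A$ be defined over $K=k(X)$. Put $n=4$ if $k$ has characteristic $3$, and $n=3$ otherwise. The field $K'=K(A[n],\mu_n)$ is Galois over $K$, of degree
$$\delta\leq N_g:=2\cdot4^{4g^2}.$$
Let $X'$ be the normalization of $X$ in $K'$. By Raynaud's criterion (\cite{SGA7}, IX, 4.7), the variety $A_{K'}$ is everywhere semistable. In particular, all the finite monodromy groups of $A$ have order at most $N_g$.

Let $h'$ be the height of $A_{K'}$, computed on $X'$. The definition of the base change conductor gives:
\begin{equation}\label{eqheight}
h(A)=\frac{h'}{\delta}+\sum_vc_v(A)\deg v.
\end{equation}

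By Zarhin's trick, $J=(A\times A^t)^4_{K'}$ has a principal polarization. Its $n$-torsion is rational over $K'$, so it also has a symplectic level $n$ structure. We use \S\ref{moduli} with $\gamma=8g$. The point of $M(K')$ so obtained extends to a morphism $x:X'\to\overline M$, and $x^*\mathcal G$ is the identity component of the N\'eron model of $J$. A semistable abelian variety and its dual have the same height (\cite{MB}, IX, 2.4), so $J$ has height $8h'$. By (M2), the degree of $(\rho x)^*\mathcal L$ is a fixed positive multiple of $h'$. Hence $h'\geq0$, and \eqref{eqheight} gives:
\begin{equation}\label{eqbounds}
h'\leq N_g\,h(A),\qquad\sum_vc_v(A)\deg v\leq h(A).
\end{equation}

\begin{lemma}\label{meet}
Let $Z$ be a closed subscheme of $M^*$. There is a constant $C_Z$, independent of $k$, $X$ and $A$, with the following property. If $\rho x$ does not send the generic point of $X'$ into $Z$, then the divisor $(\rho x)^{-1}(Z)$ has degree at most $C_Z\,h(A)$.
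\end{lemma}

\begin{proof}
Choose $b\geq1$ such that $\mathcal I_Z\otimes\mathcal L^{b}$ is generated by its global sections. One of these pulls back to a non-zero section of $(\rho x)^*\mathcal L^b$, which vanishes on $(\rho x)^{-1}(Z)$. We conclude by \eqref{eqbounds}.
\end{proof}

For a closed point $w$ of $X'$, let $m_w$ be the multiplicity of $x^*D$ at $w$. It is zero if and only if $A_{K'}$ has good reduction at $w$. Since $D$ is reduced, it is a closed subscheme of $\rho^{-1}(Z)$, where $Z$ is the reduced boundary of $M^*$. Lemma \ref{meet} then provides a constant $C_1$, depending only on $g$, such that:
\begin{equation}\label{eqm}
\sum_wm_w\deg w\leq C_1\,h(A).
\end{equation}

\begin{theorem}\label{global}
There is a constant $C(g)$, depending only on $g$, such that $\mathfrak f(A)\leq C(g)\,h(A)$.
\end{theorem}

\begin{proof}
Let $v$ be a place of bad reduction and let $w$ be a place above $v$.
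\begin{itemize}
\item[$\bullet$] If $A$ is semistable at $v$, then $f_v(A)=\tau_v(A)\leq g$ and $m_w\geq1$.
\item[$\bullet$] Otherwise, $f_v(A)-\tau_v(A)\geq2$. By Theorem \ref{upper}, we get
$$f_v(A)\leq(g+1)\,(f_v(A)-\tau_v(A))\leq16(g+1)N_g\,c_v(A).$$
\end{itemize}
Multiply by $\deg v$, which is at most $\deg w$, and sum over $v$. By \eqref{eqbounds} and \eqref{eqm}, the constant $C(g)=gC_1+16(g+1)N_g$ has the required property.
\end{proof}

\section{\textsc{Abelian varieties over a global function field}}

We keep the notation of Section \ref{secglobal}, with $k=\mathbb F_q$ of characteristic $p$. The curve $X$ and the dimension $g$ are fixed, and we write $h=h(A)$. Implied constants depend only on $X$, on $g$ and on the parameters shown as subscripts.

\subsection{Abelian varieties of bounded height}

\begin{theorem}\label{northcott}
For each real number $h_0$, there are only finitely many $K$-isomorphism classes of abelian varieties $A$ of dimension $g$ with $h(A)\leq h_0$.
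\end{theorem}

\begin{proof}
We first bound the discriminant of $K'/K$. This extension is unramified at the places of good reduction. Let $v$ be a bad place, and let $\lambda\geq0$ be the largest ramification break of $K'/K$ at $v$ in the upper numbering (with $\lambda=0$ in the tame case). Let $\ell$ be the prime dividing $n$. For $0<y<\lambda$, the ramification group $I_v^y$ acts non-trivially on $A[n]$, hence on $V_\ell A$. Therefore:
$$\lambda\leq\int_0^\infty\codim\,(V_\ell A)^{I_v^y}\,dy=\Sw_v(A).$$
The exponent of the discriminant at $v$ is at most $\delta(1+\lambda)$, and so at most $N_g\,f_v(A)$. By Theorem \ref{global}, the discriminant has bounded degree. A global function field has only finitely many separable extensions of given degree and discriminant (\cite{Gos}, 8.23.5). So there are only finitely many possibilities for $K'$.

Fix $K'$. By \eqref{eqbounds}, the point $\rho x\in M^*(K')$ has bounded height with respect to the ample bundle $\mathcal L$. The constant field being finite, there are only finitely many such points, and so only finitely many possibilities for $J$. Finally, $A$ is isomorphic to an abelian subvariety of $\Res_{K'/K}J$. An abelian variety over a field has only finitely many abelian subvarieties up to isomorphism \cite{LOZ}.
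\end{proof}

\begin{remark}
The stable height and the set of bad places do not suffice for this conclusion. Over $\mathbb F_2(t)$, the curves $E_j$ of Example \ref{example} all have stable height $0$ and good reduction outside $t=0$.
\end{remark}

\subsection{The rank and the special value}

Let $L(A,T)$ be the $L$-function of $A$ in the variable $T=q^{-s}$. Let $r_{\mathrm{an}}$ be its order of vanishing at $T=q^{-1}$, and let $L^*(A)$ be the value of $L(A,T)/(1-qT)^{r_{\mathrm{an}}}$ at that point. One knows that $\rk A(K)\leq r_{\mathrm{an}}$ (\cite{Tat}, \cite{Sch}). The next proof is the usual argument with the explicit formula, as in \cite{Bru} and \cite{HP}.

\begin{theorem}\label{rank}
One has $\rk A(K)\leq r_{\mathrm{an}}\ll(h+2)/\log(h+2)$. For every $\varepsilon>0$, one has $|L^*(A)|\ll_\varepsilon H(A)^\varepsilon$.
\end{theorem}

\begin{proof}
By the trace formula and Deligne's purity theorem \cite{Del}, we can write $L=P_1/(P_0P_2)$. Here $P_0$ and $P_2$ have degree at most $2g$, with inverse roots of absolute value $q^{1/2}$ and $q^{3/2}$ respectively, and
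$$P_1(T)=\prod_{j=1}^b(1-qe^{i\vartheta_j}T),\qquad\vartheta_j\in\mathbb R/2\pi\mathbb Z.$$
The Grothendieck--Ogg--Shafarevich formula gives $b=\mathfrak f(A)+O(1)$. So $b\ll h+1$ by Theorem \ref{global}. The local trace at a point of $X(\mathbb F_{q^m})$ has absolute value at most $2gq^{m/2}$. The trace formula therefore gives:
\begin{equation}\label{eqsums}
\Big|\sum_je^{im\vartheta_j}\Big|\ll q^{m/2}\qquad(m\geq1).
\end{equation}

The Fej\'er kernel $\sum_{|m|<Y}(1-|m|/Y)e^{im\vartheta}$ is non-negative and takes the value $Y$ at $0$. Summing it over the $\vartheta_j$ gives $Y\,r_{\mathrm{an}}\leq b+O(q^{Y/2})$. The first assertion follows with $Y=\lceil\log_q(h+2)\rceil$.

Let $\eta>0$. The function $\log|1-e^{i\vartheta}|$ is upper semi-continuous and has mean $0$. It is thus bounded above by a real trigonometric polynomial $\psi$ of mean at most $\eta$. By \eqref{eqsums}:
$$\sum_{\vartheta_j\neq0}\log|1-e^{i\vartheta_j}|\leq\sum_j\psi(\vartheta_j)-r_{\mathrm{an}}\psi(0)\leq\eta b+O_\eta(1+r_{\mathrm{an}}).$$
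Moreover $|P_0(q^{-1})P_2(q^{-1})|\gg1$. Since $b\ll h+1$ and $r_{\mathrm{an}}=o(h)$, the second assertion follows by taking $\eta$ small enough.
\end{proof}

\subsection{The Brauer--Siegel bounds}

We normalize the N\'eron--Tate pairing $\langle\,,\rangle:A(K)\times A^t(K)\to\mathbb Q$ by degrees, without the factor $\log q$. It is non-degenerate modulo torsion, and it is multiplied by $\delta$ when $K$ is replaced by $K'$. It takes an integer value on $(a,a')$ if $a$ reduces to the identity component at every place (\cite{MB}, III). The regulator $\Reg(A)$ is the absolute value of its determinant modulo torsion. Two lemmas are needed.

\begin{lemma}\label{torsion}
The groups $A(K)_{\mathrm{tors}}$ and $A^t(K)_{\mathrm{tors}}$ have order $O((h+1)^g)$.
\end{lemma}

\begin{proof}
Let $s$ be the $p$-rank of $A$. The locus where the $p$-rank is less than $8s$ is closed in $M\otimes\mathbb F_p$, and it does not contain the image of the generic point of $X'$. Apply Lemma \ref{meet} to its closure in $M^*$. Together with Theorem \ref{global}, this shows that the places at which $A$ has bad reduction, or good reduction of $p$-rank less than $s$, have total degree $O(h)$.

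For $m$ large in terms of $X$, the places of degree $m$ have total degree at least $q^m/2$. So there is a place $v$ with $q^{\deg v}\ll h+1$ at which $A$ has good reduction of $p$-rank $s$.

Reduction at $v$ is injective on the torsion of order prime to $p$. Over the completed local ring at $v$, the \'etale quotient of $\mathcal N[p]$ has order $p^s$. This is also the number of geometric points of $A[p]$. So the connected part of $\mathcal N[p]$ has no non-zero geometric point, and reduction is injective on all the torsion. By Weil's bound, $|A(K)_{\mathrm{tors}}|\leq(1+q^{(\deg v)/2})^{2g}$. The same place works for the isogenous variety $A^t$.
\end{proof}

The next lemma uses only the component groups over $K'$. No estimate for the component groups at the wild places of $K$ is required.

\begin{lemma}\label{regulator}
For every $\varepsilon>0$, one has $\Reg(A)\gg_\varepsilon H(A)^{-\varepsilon}$.
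\end{lemma}

\begin{proof}
For each place $v$ of $K$, choose a place $w$ of $K'$ above $v$. Put $m_v=m_w$, and let $\Phi'_v$ be the geometric component group of $A_{K'}$ at $w$. Let $\Gamma$ be the kernel of $A(K)\to\prod_v\Phi'_v$. Since $K'/K$ is Galois, the elements of $\Gamma$ reduce to the identity component at every place of $K'$. So $\delta\langle\,,\rangle$ is integral on $\Gamma\times A^t(K)$. With $r=\rk A(K)$, this gives:
$$\Reg(A)\geq\delta^{-r}\prod_v|\Phi'_v|^{-1}.$$
We have $\delta\leq N_g$, and $r=o(h)$ by Theorem \ref{rank}. It remains to treat the product.

The group $\Phi'_v$ is trivial if $m_v=0$. It is a direct factor of the component group of $J$, so $\log|\Phi'_v|\ll\log(2m_v)$ by \eqref{eqphi} if $m_v\geq1$. By \eqref{eqm}, we have $\sum_vm_v\deg v\ll h$. Let $Y\geq1$. The finitely many places of degree at most $Y$ contribute $O_Y(\log(h+2))$ to $\sum_v\log|\Phi'_v|$. The other places contribute $O(\sum_{\deg v>Y}m_v)=O(h/Y)$. We conclude by taking $Y$ large enough.
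\end{proof}

\begin{theorem}\label{BS}
Let $\varepsilon>0$. If $\Sha(A)$ is finite, then:
$$H(A)^{-\varepsilon}\ll_\varepsilon|\Sha(A)|\cdot\Reg(A)\ll_\varepsilon H(A)^{1+\varepsilon}.$$
\end{theorem}

\begin{proof}
The lower bound follows from Lemma \ref{regulator}. By the theorem of Kato and Trihan \cite{KT}, the finiteness of $\Sha(A)$ implies the formula of Birch and Swinnerton-Dyer. With our normalizations, it reads:
$$L^*(A)=\frac{|\Sha(A)|\cdot\Reg(A)\cdot\mathcal T(A)}{|A(K)_{\mathrm{tors}}|\cdot|A^t(K)_{\mathrm{tors}}|}\cdot\frac{q^{g(1-g_X)}}{H(A)},$$
where $g_X$ is the genus of $X$ and $\mathcal T(A)\geq1$ is the product of the Tamagawa numbers. The upper bound now follows from Theorem \ref{rank} and Lemma \ref{torsion}.
\end{proof}

\end{document}
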